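\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand*{\block}[1]{\par\smallskip\noindent\textbf{#1.~}}
\newcommand*{\BWT}{\mathsf{BWT}}
\newcommand*{\BBWT}{\mathsf{BBWT}}
\newcommand*{\Sync}{\mathsf{Sync}}
\newcommand*{\nxt}{\mathsf{next}}
\newcommand*{\dol}{\texttt{\$}}
\newcommand*{\FF}{\mathbb{F}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}

\title{Constructing the Bijective and the Extended Burrows--Wheeler Transform in Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The bijective Burrows--Wheeler transform (BBWT) and the extended BWT (eBWT) are variants of the BWT that need no end marker.
The fastest known algorithms for them take linear time, although $n$ characters from an alphabet of size $\sigma$ fit into $O(n/\log_\sigma n)$ machine words.
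We construct both transforms deterministically in the word RAM model in
$O(n\min\{1,\lg\sigma/(\sqrt{\lg n}\,(\lg\lg n)^{\eps})\})$ time and $O(n\lg\sigma)$ bits, for a small constant $\eps>0$.
To this end, we show that the BBWT is the run-by-run difference of the BWTs of two strings of length $O(n)$.
We also speed up the construction of the BWT itself, for which the best known bound on small alphabets was $O(n\lg\sigma/\sqrt{\lg n})$.
\end{abstract}

\section{Introduction}

The Burrows--Wheeler transform (BWT)~\cite{bw} sorts the suffixes of a string $T\dol$, where $\dol$ is a unique smallest end marker, and lists the character in front of each suffix.
Many compressors and text indexes are built on it.
Two of its variants do without the marker.
The \emph{extended} BWT (eBWT)~\cite{mantaci} sorts the rotations of a multiset of primitive strings.
The \emph{bijective} BWT (BBWT)~\cite{gil,kufleitner} is the eBWT of the Lyndon factors of $T$, and is a bijection on the strings of each length.
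Like Bannai et al.~\cite{source}, we refer to the original transform as the \emph{traditional} BWT.

\block{Related Work}
Consider an input of $n$ characters from an integer alphabet of size $\sigma=n^{O(1)}$.
Hon et al.~\cite{hon} built the eBWT in $O(n\lg n)$ time and $O(n\lg\sigma)$ bits.
Bonomo et al.~\cite{bonomo} built the BBWT in $O(n\lg n/\lg\lg n)$ time and reduced the eBWT to it.
Bannai, K\"arkk\"ainen, K\"oppl, and Pi\k{a}tkowski~\cite{source} reached $O(n)$ time for both transforms by adapting induced suffix sorting~\cite{nong}.
Their algorithm writes a circular suffix array, and thus needs $\Omega(n)$ time and $\Omega(n\lg n)$ bits in the worst case.
Further linear-time algorithms are due to Boucher et al.~\cite{boucher} and Olbrich et al.~\cite{oob}.
Other work addresses repetitive inputs~\cite{olbrich} or trades time for very small working space~\cite{inplace,koppli}; see also the survey~\cite{survey}.
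We know of no earlier algorithm for either transform with $o(n)$ worst-case time, even on binary strings.

More is known about the traditional BWT.
Munro et al.~\cite{mnn} built it deterministically in $O(n)$ time and $O(n\lg\sigma)$ bits.
Kempa and Kociumaka~\cite{kk19} achieved $O(n\lg\sigma/\sqrt{\lg n})$ time within the same space for $\lg\sigma\le\sqrt{\lg n}$.
They also proved that a faster algorithm for binary strings would improve the $O(m\sqrt{\lg m})$ bound of Chan and P\u{a}tra\c{s}cu~\cite{chan} for counting the inversions among $m$ numbers.
This barrier is shared by many problems~\cite{kk25}, and was still reported as standing in August 2026~\cite{kk26}.

\block{Our Result}
We break the linear bound for the BBWT and the eBWT, and also go below the best known bound for the traditional BWT.
Throughout, $\eps:=10^{-8}$.

\begin{theorem}\label{thmMain}
Given a packed input of $n$ characters from an alphabet of size $2\le\sigma\le n^{O(1)}$, the BBWT, the eBWT, and the traditional BWT can be computed deterministically in
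\[
O\!\left(n\cdot\min\left\{1,\ \frac{\lg\sigma}{\sqrt{\lg n}\,(\lg\lg n)^{\eps}}\right\}\right)
\]
time and $O(n\lg\sigma)$ bits of space.
\end{theorem}

For constant alphabets, the time is $o(n/\sqrt{\lg n})$.
The reduction of~\cite{kk19} therefore also counts inversions in $o(m\sqrt{\lg m})$ time.
The proof has two independent parts. One is a black-box reduction (Section~\ref{secReduction}).

\begin{theorem}\label{thmReduction}
Computing the BBWT or the eBWT reduces deterministically, in $O(n/\log_\sigma n)$ time and words of space, to computing the traditional BWTs of two strings of length $\Theta(n)$ over the same alphabet.
\end{theorem}

Together with~\cite{kk19,mnn}, this already gives Theorem~\ref{thmMain} without the factor $(\lg\lg n)^\eps$.
The other part (Section~\ref{secAcceleration}) gains this factor by transposing small packed matrices faster than divide and conquer does.
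The XOR program behind it (Lemma~\ref{lemProgram}) adapts the network in OpenAI's preprint on integer multiplication~\cite{openai}, to which we owe that idea.
We prove our variant in full, so no claim of that preprint is assumed.
Its constants are huge, and this second gain is of purely asymptotic interest.

\section{Preliminaries}

We work in the word RAM with words of $\Theta(\lg n)$ bits, and assume that $n$ exceeds a suitable constant.
The alphabet is $\Sigma=[0..\sigma)$, and $\dol\notin\Sigma$ is smaller than all its characters.
Let
\[
c:=\lceil\lg(\sigma+1)\rceil \quad\text{and}\quad b:=\max\{1,\lfloor \lg n/(16c)\rfloor\}=\Theta(\log_\sigma n).
\]

\block{Packing}
Strings are \emph{packed}, i.e., stored contiguously with $O(c)$ bits per character.
A function of at most $\frac12\lg n$ bits that is computable in $n^{o(1)}$ time can be tabulated in $n^{1/2+o(1)}$ time and space.
We call such costs \emph{negligible}, and an evaluation of a tabulated function a \emph{lookup}.
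If $b=1$, we replace lookups on $O(b)$ characters by direct computation.
We can thus copy, compare, or re-encode $m$ characters in $O(1+m/b)$ time.
Radix sort orders $O(n/b)$ keys of $O(\lg n)$ bits in $O(n/b)$ time.

\block{Strings and Orders}
Positions start at one, and $S[i..j)$ stands for $S[i..j-1]$.
We write $\prec$ for the lexicographic order, in which a proper prefix precedes its extensions.
A nonempty string is \emph{primitive} if it is not a power of a shorter string.
The \emph{conjugates} of a string are its rotations.
The \emph{$\omega$-order} compares strings $U$ and $V$ by comparing $U^\omega=UU\cdots$ with $V^\omega$.
A \emph{run} is a maximal substring of equal characters.

\block{Lyndon Words}
A \emph{Lyndon word} is a nonempty string that is smaller than all its nonempty proper suffixes.
A primitive string has exactly one Lyndon conjugate.
Every string $T$ has a unique \emph{composed Lyndon factorization} $T=T_1^{\tau_1}\cdots T_t^{\tau_t}$ with Lyndon words $T_1\succ\dots\succ T_t$ and all $\tau_x\ge1$~\cite{cfl}.
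We use two standard facts~\cite{duval}.
\begin{itemize}
\item[(L1)] The suffixes starting at the Lyndon factors decrease strictly from left to right.
\item[(L2)] $|T_1|$ is the least $p\ge1$ with $T[p+1..|T|]\prec T$. If these two strings have a longest common prefix of length $\ell$, then $\tau_1=1+\lfloor\ell/p\rfloor$.
\end{itemize}

\block{Repetitions}
A \emph{repetition} of $S$ with period $p$ is an interval $[s..f)$ of length at least $2p$ such that $S[s..f)$ has smallest period $p$ and cannot be extended to either side with this period.
Its \emph{root} is the Lyndon conjugate of $S[s..s+p)$.
By the periodicity lemma~\cite{fw}, each of its substrings of length at least $2p$ has smallest period $p$, and two distinct repetitions with periods $p$ and $p'$ share fewer than $p+p'$ positions.

\begin{lemma}[{\cite[Sect.~1.2]{krrw}}]\label{lemExtension}
A packed string of length $n$ can be preprocessed deterministically in $O(n/b)$ time and space for the following constant-time query.
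Given the endpoints of a substring, decide whether its smallest period is at most half its length, and if so, return this period and the repetition extending the substring.
\end{lemma}

\block{Burrows--Wheeler Transforms}
For $Y\in\Sigma^*\dol$, we set $Y[i]:=\dol$ for $i\le0$.
Then $\BWT(Y)$ lists the characters $Y[i-1]$ in the order of the suffixes $Y[i..|Y|]$.
The eBWT of a multiset of primitive strings lists the last characters of all their conjugates in $\omega$-order, with multiplicities.
Such a multiset is given as a packed concatenation, together with a bit vector marking the ends of the strings.
Finally, $\BBWT(T)$ is the eBWT of the multiset with $\tau_x$ copies of each $T_x$.
In all three cases, the output is the packed transformed string.

\section{Reviewing Sublinear BWT Construction}\label{secReview}

We recall the algorithm of Kempa and Kociumaka~\cite{kk19}, with enough detail to show that only one of its steps needs more than $O((n/b)\lg b)$ time.
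Let $Y\in\Sigma^*\dol$ have length $n$, and assume $c\le\lg^{2/3}n$.
A position $i\le n-3b+2$ is \emph{periodic} if $Y[i..i+3b-1)$ has a period of at most $b/3$.

\begin{lemma}[{\cite[Thms.~4.3 and~8.11]{kk19}}]\label{lemSync}
In $O(n/b)$ time and space, we can deterministically compute a set $\Sync\subseteq[1..n-2b+1]$ of size $O(n/b)$, together with the order of the suffixes starting in it, such that
\begin{enumerate}
\item for $i\le n-2b+1$, the string $Y[i..i+2b)$ determines whether $i\in\Sync$, and
\item for $i\le n-3b+2$, the set $\Sync\cap[i..i+b)$ is empty if and only if $i$ is periodic.
\end{enumerate}
\end{lemma}

We give each position $i$ a \emph{label}.
If $\Sync\cap[i..i+b)$ is nonempty with minimum $s$, then $i$ is \emph{regular} and has the label $Y[i..s+2b)$.
If $i$ is periodic, its label is $Y[i..i+3b-1)$.
Each of the remaining $O(b)$ positions has $i>n-3b+2$ and gets the label $Y[i..n]$.
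By Lemma~\ref{lemSync} and the uniqueness of $\dol$, every position at which a label occurs has that label.
Hence $\BWT(Y)$ consists of one \emph{block} per label, in the lexicographic order of the labels.
There are at most $n^{1/4}$ strings shorter than $3b$, so we can concatenate the blocks in $O(n/b)$ time once we have them.
A label of the third kind has a block of one character.

\block{Regular Blocks}
For a sequence $W_1,\dots,W_m$ of strings of length $\ell$ and a string $U$ with $|U|<\ell$, let $\nxt(U)$ list the characters $W_j[|U|+1]$ of all $W_j$ with prefix $U$, by increasing $j$.
These lists are the nodes of a wavelet tree.
We take $\ell=3b$ and the sequence of the strings
\begin{equation}\label{eqContexts}
Y[s..s+2b)\,Y[s-1]\,Y[s-2]\cdots Y[s-b]\qquad(s\in\Sync),
\end{equation}
ordered by the suffixes $Y[s..n]$.
Let $UV$ be a regular label with $|V|=2b$, and let $\overline U$ be the reverse of $U$.
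The positions with this label are the positions $s-|U|$ for which the string~\eqref{eqContexts} starts with $V\overline U$.
Their suffixes are ordered like the suffixes $Y[s..n]$, so the block of $UV$ is $\nxt(V\overline U)$.

A string $UV$ with $U\in\Sigma^*$, $|U|<b$, and $|V|=2b$ is a regular label if and only if $\nxt(V\overline U)$ is nonempty and no length-$2b$ substring of $UV$ starting in $U$ occurs at a position of $\Sync$.
Hence we can list the regular labels in $O(n/b)$ time.

\begin{lemma}\label{lemPeriodic}
The blocks of all periodic labels can be computed in $O((n/b)\lg b)$ time and $O(n/b)$ space.
\end{lemma}
\begin{proof}
We count in a table the strings $Y[i..i+4b)$, truncated at the end of $Y$, for $i\equiv1\pmod b$.
Each distinct string passes its count to its first $b$ substrings of length $3b-1$.
This gives the periodic labels and the lengths of their blocks.

Each occurrence of a periodic label lies in exactly one repetition with period $p\le b/3$ and length at least $3b-1$.
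These repetitions become disjoint when we remove the first $\lceil 2b/3\rceil$ positions of each.
So there are $O(n/b)$ of them, of total length $O(n)$.
We find them by applying Lemma~\ref{lemExtension} to $Y[i..i+b)$ for all $i\equiv1\pmod b$.
A position with label $P$ is preceded by $P[p]$ unless it starts its repetition.
We therefore fill the block of $P$ with $P[p]$, and it remains to locate and correct one entry per repetition.

\block{Order in a Block}
Let $[s..f)$ be one of the repetitions. Since $\dol$ is unique, $f\le n$.
The position $f-3b+1$ is periodic and $f-3b+2$ is not, so $f-2b+1\in\Sync$.
We call the rank of its suffix among those starting in $\Sync$ the \emph{key} of the repetition.
The repetition is \emph{falling} if $Y[f]<Y[f-p]$, and \emph{rising} otherwise.

All suffixes with label $P$ follow the same infinite periodic string until their repetitions end.
Hence the block starts with the positions $i$ in falling repetitions, sorted by increasing $f-i$ and then by increasing key.
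Read from its right end, it starts with the positions in rising repetitions, sorted by increasing $f-i$ and then by decreasing key.
By this symmetry, it suffices to treat the falling repetitions with a common root $H$ of length $p$.

\block{Locating the Entries}
Each of them spells $H'H^aH''$ for a proper suffix $H'$ and a proper prefix $H''$ of $H$; we obtain $H$ and $|H'|$ by a lookup.
We number them by increasing $|H''|$ and then by key.
For the $j$-th one, let $h_j$, $a_j$, and $t_j$ be the values of $|H'|$, $a$, and $|H''|$, and let $u_j:=a_jp+h_j$.

Consider the label in which $H$ first occurs after $h<p$ characters.
Its positions correspond to the pairs $(a,j)$ with $a\ge0$, $ap+h\le u_j$, and $ap+h+t_j\ge3b-1$.
Here $ap+h+t_j$ is the distance $f-i$, so these pairs appear in the block in lexicographic order.
The pairs with $a\ge0$ that violate the last inequality all satisfy $ap+h\le u_j$ and precede the other pairs.
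Let $\eta(h)$ be their number.
The start of the $j$-th repetition is the pair $(a_j,j)$ for $h=h_j$, so its index in its block is
\[
\sum_{j'}\min\{a_j,a_{j'}\}+|\{j':a_{j'}<a_j,\ h_{j'}\ge h_j\}|+|\{j'\le j:u_{j'}\ge u_j\}|-\eta(h_j).
\]
The first two terms count the pairs with $a<a_j$, and the third counts those with $a=a_j$.

We do the sorting for all roots together by radix sort.
The first term then follows from prefix sums.
For the second, we sweep by increasing $a_j$ and keep the values $h_{j'}$ in a binary tree with subtree counters, at $O(\lg b)$ time per repetition.
For the third, we sweep by increasing $j$ and keep the values $u_{j'}$ in a binary trie with counters.
We encode $u$ by its bit length in unary followed by its bits, which preserves the order.
This takes $O(\lg(2+u_j))=O(\lg b+u_j/b)$ time per repetition.
Since the $u_j$ sum to $O(n)$, the trie has $O(\sqrt n)$ leaves.
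Finally, a histogram of the $t_j$ gives all values $\eta(h)$ in $O(b^2)$ time per root, which is negligible.
\end{proof}

The only expensive step is thus the computation of the lists $\nxt(U)$.

\section{Our Acceleration}\label{secAcceleration}

The known wavelet tree algorithms~\cite{babenko,mnv} split a packed list by $k$ key bits in $k$ passes.
For a suitable $k=\Theta(\lg\lg n)$, we do so at the cost of $O(k^{1-2\eps})$ passes.
We reduce the splitting to transpositions and the transpositions to shears, and perform the shears recursively with one fixed program.

\subsection{A Program That Saves Shears}

Let $v:=\binom{16}{3}=560$, $K:=470v^2$, and $C:=289K-16v$.
We write $\oplus$ for the bitwise XOR of arrays, $\otimes$ for the Kronecker product, and $I$ for identity matrices.

\begin{lemma}\label{lemProgram}
Let $\Phi_M$, for $M\in\FF_3^{289\times289}$, be maps that permute the bits of an array and satisfy $\Phi_M\Phi_{M'}=\Phi_{M+M'}$.
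There are fixed invertible matrices $M_1,\dots,M_K$ and a fixed program that turns any $K$ arrays $A_1,\dots,A_K$ into $\Phi_{M_1}A_1,\dots,\Phi_{M_K}A_K$.
It consists of copying arrays, XORing arrays, and at most $C$ applications of maps $\Phi_M$ with $\rank M=1$.
\end{lemma}

Treating the arrays separately would take $289K$ such applications; what matters is that $C<289K$.

\begin{proof}
We call the $v$ three-element subsets of $[1..16]$ \emph{triples}, and write $\gamma\sim\delta$ if $|\gamma\cap\delta|=1$.
Each triple is in this relation with $3\binom{13}{2}=234$ others.
Let $\chi_\gamma\in\FF_3^{16}$ be the indicator vector of $\gamma$.
Define the column $u_\gamma:=(\chi_\gamma,1)^{\mathsf T}$, the row $\varphi_\gamma:=(-\chi_\gamma,1)$, and $P_\gamma:=u_\gamma\varphi_\gamma\in\FF_3^{17\times17}$.
Over $\FF_3$, the product $\varphi_\gamma u_\delta=1-|\gamma\cap\delta|$ is $1$ for $\gamma=\delta$ and $0$ for $\gamma\sim\delta$.
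So $P_\gamma$ is an idempotent of rank one, and
\begin{equation}\label{eqRanks}
\rank(I-P_\gamma)=16,\qquad \rank(I-P_\gamma-P_\delta)\le15\quad\text{for }\gamma\sim\delta,
\end{equation}
because the last matrix annihilates the independent vectors $u_\gamma$ and $u_\delta$.
Moreover, $|\gamma\cap\delta|$ is odd exactly if $\gamma=\delta$ or $\gamma\sim\delta$. Hence any arrays $\xi_\gamma$ satisfy
\begin{equation}\label{eqParity}
\bigoplus_{i\in\delta}\ \bigoplus_{\gamma\ni i}\xi_\gamma=\xi_\delta\oplus\bigoplus_{\gamma\sim\delta}\xi_\gamma .
\end{equation}

\block{Frames}
For the analysis, each stored array $A$ carries a matrix $M$, its \emph{frame}, and has the \emph{value} $\Phi_{-M}A$.
To \emph{move} the array to the frame $M'$ means to apply $\Phi_{M'-M}$ to it.
A move keeps the value.
It \emph{costs} $\rank(M'-M)$ applications, since $M'-M$ is a sum of that many matrices of rank one.
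To \emph{add} an array to another one in the same frame means to XOR it onto that array, which XORs their values.
We may choose the initial frames of the inputs freely.
If an input $A$ starts in the frame $M$, and its value ends up in an array with frame $M'$, then that array is $\Phi_{M'-M}A$.

\block{A Gadget}
Let $F$ map $17\times17$ matrices to frames such that $\rank(F(N)-F(N'))=\rank(N-N')$.
The gadget starts with arrays $x_\gamma$ in frame $F(P_\gamma)$ and $y_\gamma$ in frame $F(0)$ for all triples $\gamma$, and arrays $z_{\gamma\delta}$ in frame $F(0)$ for all ordered pairs $\gamma\sim\delta$.
It performs each of the following steps for all indices before the next step.
\begin{enumerate}
\item Add $z_{\gamma\delta}$ to $y_\delta$.
\item Move $z_{\gamma\delta}$ to $F(P_\gamma)$, and add $x_\gamma$ to it.
\item Move $x_\gamma$ to $F(I)$.
\item For $i\in[1..16]$, form the temporary array $\bigoplus_{\gamma\ni i}x_\gamma$ in frame $F(I)$, move it to $F(0)$, add it to every $y_\delta$ with $i\in\delta$, and discard it.
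\item Move $y_\delta$ and $z_{\gamma\delta}$ to $F(I-P_\delta)$, and add $z_{\gamma\delta}$ to $y_\delta$.
\item Move $z_{\gamma\delta}$ to $F(I)$, and add $x_\gamma$ to it.
\end{enumerate}
In terms of values, Steps 1 and 5 together add $\bigoplus_{\gamma\sim\delta}x_\gamma$ to $y_\delta$, as the initial values of the $z_{\gamma\delta}$ cancel.
With Step 4 and~\eqref{eqParity}, the net effect is to add the value of $x_\delta$ to that of $y_\delta$.
The values of the $x_\gamma$ never change, and Step 6 restores those of the $z_{\gamma\delta}$.
By~\eqref{eqRanks}, the cost is $16$ for each $x_\gamma$ and each $y_\delta$, at most $1+15+1=17$ for each $z_{\gamma\delta}$, and $16\cdot17=272$ for all temporary arrays together.

\block{The Program}
For each ordered pair of triples $(\alpha,\beta)$, let $Q:=P_\alpha\otimes P_\beta$, an idempotent of rank one.
We take two inputs for this pair, $x_{\alpha\beta}$ in frame $Q$ and $y_{\alpha\beta}$ in frame $0$.
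\begin{itemize}
\item[(a)] For each $\beta$, run the gadget over all $\alpha$ with $F(N)=N\otimes P_\beta$.
Now $x_{\alpha\beta}$ has the frame $I\otimes P_\beta$, and $y_{\alpha\beta}$ has the frame $I\otimes P_\beta-Q$.
\item[(b)] Copy $y_{\alpha\beta}$, move the copy to the frame of $x_{\alpha\beta}$ at cost $1$, and add it to $x_{\alpha\beta}$.
\item[(c)] Move $x_{\alpha\beta}$ and $y_{\alpha\beta}$ by adding $(I-P_\alpha)\otimes(I-P_\beta)$ to their frames, at cost $256$ each.
Now $y_{\alpha\beta}$ has the frame $(I-P_\alpha)\otimes I$, and $x_{\alpha\beta}$ has the frame $(I-P_\alpha)\otimes I+Q$.
\item[(d)] For each $\alpha$, run the gadget over all $\beta$ with $F(N)=(I-P_\alpha)\otimes I+P_\alpha\otimes N$.
Now $x_{\alpha\beta}$ has the frame $I$, and $y_{\alpha\beta}$ has the frame $I-Q$.
\end{itemize}
In terms of values, we have added $x$ to $y$, then $y$ to $x$, and then $x$ to $y$. This swaps the two values.
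Hence the final $x_{\alpha\beta}$ is the input $y_{\alpha\beta}$ permuted by $\Phi_I$, and the final $y_{\alpha\beta}$ is the input $x_{\alpha\beta}$ permuted by $\Phi_{I-2Q}$.
The matrix $I-2Q$ is invertible because its square is $I$.
The pair has cost $2(16+256+16)+1=2\cdot289-1$.

Each of the $2v$ gadgets takes $234v$ further inputs of its own as its arrays $z_{\gamma\delta}$, with initial frame $F(0)$.
Afterwards, we move them from $F(I)$ to $F(0)+I$.
This costs $289-17$ each, because $F(I)-F(0)$ is an idempotent of rank $17$.
So each of these inputs is permuted by $\Phi_I$, at a cost of at most $289$.
There are $2v^2+468v^2=K$ inputs, and the total cost is at most $289K-v^2+2v\cdot272=289K-16v=C$.
\end{proof}

\subsection{Transposing and Splitting}

Let $k$ be the largest power of $289$ with $D:=3^k\le\lg^{1/10}n$. Then $k=\Theta(\lg\lg n)$.
A \emph{grid} consists of $D\times D$ \emph{cells} of $\lfloor\lg n/(8D)\rfloor$ bits each, with one word per row.
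We index its rows and columns by $\FF_3^k$.
A permutation of $D$ elements takes $o(\lg n)$ bits, so one lookup applies it to the cells of a row.
In $O(D)$ time, we can therefore XOR two grids, permute the rows of a grid, or permute the cells within each row.

\begin{lemma}\label{lemTranspose}
We can transpose $g$ grids in $O(gDk^{1-2\eps})+\lg^{O(1)}n$ time.
\end{lemma}
\begin{proof}
For $M\in\FF_3^{k\times k}$, the \emph{shear} $\Psi_M$ sends the cell in row $i$ and column $j$ to $(i+Mj,j)$.
Clearly $\Psi_M\Psi_{M'}=\Psi_{M+M'}$.
A transposition is the composition
\[
(i,j)\mapsto(i,j-i)\mapsto(j,j-i)\mapsto(j,i).
\]
The outer steps stay within rows and the middle one is $\Psi_I$. So it suffices to implement shears.

If $M$ and $M'$ have the same rank, then $M=AM'B$ for invertible $A$ and $B$.
In this case $\Psi_M=\Pi\Psi_{M'}\Pi^{-1}$, where $\Pi(i,j):=(Ai,B^{-1}j)$.
Thus shears of equal rank can replace each other with $O(D)$ extra time per grid.
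There are only $n^{o(1)}$ matrices, so we can precompute all these permutations.

For $e=289^r\le k$, let $\mathcal T(r)$ be the time for applying a shear of rank $e$ to $K^r$ grids.
We have $\mathcal T(0)=O(D)$, since a shear of rank one assembles each row from three rows with bit masks.
For $r\ge1$, we divide the grids into $K$ arrays of $K^{r-1}$ grids.
For $M\in\FF_3^{289\times289}$, let $\Phi_M$ apply to each grid of an array the shear whose matrix is $M\otimes I_{e/289}$, padded with zeros to size $k\times k$.
We run the program of Lemma~\ref{lemProgram}.
Each $\Phi_M$ with $\rank M=1$ is a shear of rank $e/289$, which we apply recursively.
The program applies a known shear of rank $e$ to each array, and we turn it into the desired one with suitable maps $\Pi^{-1}$ before and $\Pi$ after the program.
Hence
\[
\mathcal T(r)\le C\,\mathcal T(r-1)+O(K^rD),
\]
and $\mathcal T(r)=O(C^rD)$ because $C>K$.
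Now $C/K=289\,(1-16/(289\cdot470\cdot560))<289\,(1-2\cdot10^{-7})<289^{1-2\eps}$.
For $e=k$, the time per grid is therefore $O((C/K)^rD)=O(Dk^{1-2\eps})$.
We process the grids in batches of $K^r=k^{O(1)}$, padding the last batch.
\end{proof}

\begin{lemma}\label{lemSplit}
Consider a packed list of $m$ items of $\lambda\le\lg^{2/3}n$ bits, in which a fixed range of at most $k$ bits of each item is its key.
We can split the list stably into one packed list per key in $O(m\lambda k^{1-2\eps}/\lg n)+\lg^{O(1)}n$ time.
\end{lemma}
\begin{proof}
We divide a cell into $q=\Theta(\lg n/(D\lambda))$ slots, each with room for an item and a bit telling whether the slot is used.
Note that $q\ge1$, since $D\lambda=o(\lg n)$.
We cut the list into pieces of $q\lfloor D/2\rfloor=\Theta(\lg n/\lambda)$ items.
One lookup sorts a piece stably and writes it into a row, starting a new cell for each key.
This needs at most $\lfloor D/2\rfloor+2^k\le D$ cells.
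Every $D$ consecutive rows form a grid, giving $O(1+m\lambda/(D\lg n))$ grids.

Next, we sort the cells of each grid stably by key, in row-major order and with empty cells last.
We use the classical routing in three phases~\cite{benes}.
The bipartite multigraph joining the source row of each cell to its target row is $D$-regular, and so has a proper edge coloring with $D$ colors.
We send each cell within its row to the column given by its color, then within that column to its target row, and finally within that row to its target.

The keys of all cells of a grid take $O(D^2k)=o(\lg n)$ bits and are collected in $O(D)$ time.
One lookup on them returns the $3D$ permutations of the three phases, which also take $O(D^2k)$ bits.
For the middle phase we transpose, permute within the rows, and transpose back, using Lemma~\ref{lemTranspose} on all grids together.

The rows of a sorted grid consist of at most $D+2^k$ segments of equal keys in total.
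Going through the grids in order, we strip each segment of its unused slots and append it to the list of its key.
This takes $O(1)$ lookups per segment.
\end{proof}

\subsection{Time Complexity}

We insert Lemma~\ref{lemSplit} into the two-level scheme of~\cite{babenko,chan,mnv}.
Let $L:=\lceil k^{\eps}\sqrt{\lg n}\rceil$.

\begin{lemma}\label{lemWavelet}
If $c\le L$, then all lists $\nxt(U)$ of a sequence of $m=O(n/b)$ strings of length $3b$ can be computed in $O(nc/L)$ time and $O(n/b)$ space.
\end{lemma}
\begin{proof}
We handle the lengths $|U|$ in $O(bc/L)$ phases of $\lfloor L/c\rfloor$ consecutive values, and show that a phase takes $O(m)$ time.
All lists below are indexed by prefixes of at most $3bc\le\frac14\lg n$ bits, so an overhead of $\lg^{O(1)}n$ per list is negligible.
Their lengths are known in advance from a histogram of the strings.

The phase starting at length $a$ distributes the strings stably by their first $a$ characters in $O(m)$ time.
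Of each string it keeps the next $\lfloor L/c\rfloor$ characters, or all remaining ones, as an item of at most $L$ bits.
It then performs $O(L/k)$ rounds.
At the start of round $\rho=0,1,\dots$, there is one packed list for each value of the first $ac+\rho k$ bits of the strings.
The round has two steps.
\begin{enumerate}
\item Copy the lists, cutting each item down to the at most $k+c$ bits that follow this prefix.
For each character of the phase that starts at an offset $o<k$ in these bits, split the copies by their first $o$ bits and cut the items down to that character.
This yields $\nxt(U)$ for all $U$ of the corresponding length.
\item Split the original lists by the next $k$ bits.
\end{enumerate}
By Lemma~\ref{lemSplit}, the copying and Step 2 take $O((L/k)\cdot mLk^{1-2\eps}/\lg n)=O(m)$ time per phase.
The rest of Step 1 is done once per character, and takes $O((L/c)\cdot m(k+c)k/\lg n)=O(mLk^2/\lg n)=O(m)$ time per phase.
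The current lists and the entire output occupy $O(n/b)$ words.
\end{proof}

\begin{lemma}\label{lemBWT}
The traditional BWT can be computed within the bounds of Theorem~\ref{thmMain}.
\end{lemma}
\begin{proof}
For $c>L$, the claimed time is $O(n)$, and we use~\cite{mnn}, or a suffix array~\cite{nong} if $\sigma\ge n$.
For $c\le L$, we follow Section~\ref{secReview} and apply Lemma~\ref{lemWavelet} to the strings~\eqref{eqContexts}.
This takes $O((n/b)\lg b+nc/L)=O(nc/L)$ time and $O(n/b)$ words.
\end{proof}

\section{Our Reduction}\label{secReduction}

We now prove Theorem~\ref{thmReduction}.
Let $T=T_1^{\tau_1}\cdots T_t^{\tau_t}$ be the composed Lyndon factorization of a text of length $n$.
The idea is that once each $T_x$ has been repeated often enough, further copies only lengthen runs of the traditional BWT.

\subsection{The BBWT as a Difference}

We call exponents $e_1,\dots,e_t\ge2$ \emph{admissible} if $T_x^{e_x-1}$ is not a substring of $T_y$ for any $y\ne x$.
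For such exponents, let
\[
X:=T_1^{e_1}\cdots T_t^{e_t}\dol\qquad\text{and}\qquad X':=T_1^{e_1+\tau_1}\cdots T_t^{e_t+\tau_t}\dol .
\]
In both strings, we call the part formed by the factors $T_x$ the \emph{$x$-th power}.

\begin{lemma}\label{lemMarker}
Let $H$ and $F_1\succeq\dots\succeq F_z$ be Lyndon words.
Every occurrence of $H^e$ with $e\ge1$ in $F_1\cdots F_z$ lies within one $F_i$ or consists of $e$ whole factors equal to $H$.
\end{lemma}
\begin{proof}
Suppose that an occurrence of $H$ starts with a nonempty suffix $U$ of $F_i$ and ends with a nonempty prefix $V$ of $F_j$, where $j>i$.
Then $H\prec V\preceq F_j\preceq F_i\preceq U\prec H$, a contradiction.
So each copy of $H$ lies within one factor.
If the boundary between $F_i$ and $F_{i+1}$ separates two consecutive copies, then $F_i\preceq H\preceq F_{i+1}\preceq F_i$.
Both copies are then whole factors, and the argument propagates to their neighbors.
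\end{proof}

For admissible exponents, $T_x^{e_x-1}$ therefore occurs in $X$ and $X'$ only as a sequence of whole factors of the $x$-th power.
Likewise, it occurs in $T_y^\omega$ only for $y=x$, and only after a multiple of $|T_x|$ characters.

\begin{lemma}\label{lemDifference}
Let the exponents be admissible, and let $\BWT(X)=d_1\cdots d_{|X|}$. There are integers $a_i\ge0$ with
\[
\BWT(X')=d_1^{1+a_1}\cdots d_{|X|}^{1+a_{|X|}}\qquad\text{and}\qquad\BBWT(T)=d_1^{a_1}\cdots d_{|X|}^{a_{|X|}} .
\]
\end{lemma}
\begin{proof}
We view $X'$ as arising from $X$ by inserting $\tau_x|T_x|$ characters right after the first character of the $x$-th power, for each $x$.
The inserted positions are \emph{new}.
The other positions are \emph{old}; they correspond to the positions of $X$ and have the same preceding characters as in $X$.

\block{Old Positions}
For a position $i$ of $X$, let $G_i$ be the substring from $i$ to the end of the first power that starts at or after $i$, or to the end of $X$ if there is none.
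It ends with some $T_y^{e_y}$ or with $\dol$, and hence occurs only once in $X$.
So for $i\ne j$, neither of $G_i$ and $G_j$ is a prefix of the other.
As $G_i$ is also a prefix of the corresponding suffix of $X'$, the old suffixes have the same order in $X'$ as in $X$.

\block{New Positions}
Each conjugate $V$ of $T_x$ satisfies $V^\omega=UT_x^\omega$ for a unique, possibly empty, proper suffix $U$ of $T_x$.
Let $P_V:=UT_x^{e_x-1}$, and let $Z$ be the part of $X'$ after the $x$-th power.
The suffixes of $X'$ with prefix $P_V$ are the strings $UT_x^jZ$ for $j\in[e_x-1..e_x+\tau_x-1]$, and possibly for $j=e_x+\tau_x$.
They are consecutive in suffix order, and increase with $j$ because $Z\prec T_xZ$ by (L1).

The first of them is old, the next $\tau_x$ are new, and these $1+\tau_x$ suffixes are all preceded by the last character of $V$.
Every new position arises in this way for exactly one $V$.
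Hence $\BWT(X')$ is obtained from $\BWT(X)$ by inserting, for each $x$ and each conjugate $V$ of $T_x$, exactly $\tau_x$ copies of the last character of $V$ directly after an equal character.

It remains to determine the order of the insertions.
The string $P_V$ is a prefix of $V^\omega$.
By the remark after Lemma~\ref{lemMarker}, it is not a prefix of $(V')^\omega$ for any other conjugate $V'$ of any factor.
So $P_V$ and $P_{V'}$ have a mismatch, and compare like $V^\omega$ and $(V')^\omega$.
The insertions thus appear in $\omega$-order and spell $\BBWT(T)$.
\end{proof}

In other words, $\BWT(X)$ and $\BWT(X')$ have the same sequence of run characters, and subtracting their run lengths gives $\BBWT(T)$.
We never need to know which suffixes are new.

\subsection{Example}

The text $T=\texttt{babab}$ has $T_1=\texttt{b}$ with $\tau_1=1$ and $T_2=\texttt{ab}$ with $\tau_2=2$.
The exponents $e_1=3$ and $e_2=2$ are admissible, since $\texttt{bb}$ does not occur in $T_2$ and $\texttt{ab}$ does not occur in $T_1$. We get
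\begin{align*}
X'&=\texttt{b}^4(\texttt{ab})^4\dol, & \BWT(X')&=\texttt{b}^5\texttt{a}^4\texttt{b}^3\dol,\\
X&=\texttt{b}^3(\texttt{ab})^2\dol, & \BWT(X)&=\texttt{b}^3\texttt{a}^2\texttt{b}^2\dol.
\end{align*}
The difference is $\texttt{bbaab}$. These are indeed the last characters of the sorted conjugates $\texttt{ab},\texttt{ab},\texttt{ba},\texttt{ba},\texttt{b}$.

\subsection{Finding the Factors and the Exponents}

Bannai and Ellert~\cite{be} computed Lyndon arrays of packed strings, and Charalampopoulos et al.~\cite{squares} grouped the repetitions of a packed string by their roots.
We need related routines, and give direct proofs.

\begin{lemma}\label{lemLyndon}
For packed strings of length $O(n)$, we can compute
(a) the first composed Lyndon factor $H^\tau$ of a string $S$ in $O(1+\tau|H|/b)$ time, and
(b) the Lyndon conjugate of a primitive string $V$ in $O(1+|V|/b)$ time.
Moreover, (c) we can sort $O(n/b)$ strings of total length $O(n)$ in $O(n/b)$ time.
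\end{lemma}
\begin{proof}
(a) We speed up Duval's algorithm~\cite{duval}.
Write $S_q:=S[q+1..|S|]$.
Starting with $q=1$, we maintain that $S_h\succ S$ for all $h\in[1..q)$.
One lookup finds the least $q'\in[q..q+b)$ with $S_{q'}\preceq S$ after truncating both strings to at most $b$ characters.
If there is none, we add $b$ to $q$.
Otherwise, we compute the length $\ell$ of the longest common prefix of $S_{q'}$ and $S$ in $O(1+\ell/b)$ time.
If $S_{q'}\prec S$, we are done by (L2), and $\ell<\tau|H|$.
If not, then $\ell\ge b$, and $S_{q'+h}\succ S_h\succeq S$ for all $h\in[0..\ell]$ by induction on $h$.
We continue with $q:=q'+\ell+1$.
Each round but the last advances $q$ by $\Omega(b)$ per unit of time, and $q$ never exceeds $|H|$.

(b) For $|V|<b$, we use a lookup.
Otherwise, we find the smallest length-$b$ substring $B$ of $V^\omega$ with $O(|V|/b)$ lookups, and rotate $V$ to start with $B$.
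Let $H=UU'$ be the Lyndon conjugate of $V=U'U$, where $|U'|<|V|$.
The Lyndon factors of $U'$ are larger than $H$, and those of $U$ are not.
So the Lyndon factorization of $VV=U'HU$ consists of that of $U'$, then $H$, and then that of $U$.
We apply (a) repeatedly to $VV$ until a factor of length $|V|$ appears.
By (L1) and the minimality of $B$, the suffixes starting at the factors up to this one all begin with $B$.
By (L2), each composed factor of $U'$ is therefore longer than $b$, which gives the time bound.

(c) We cut the strings into chunks of $b$ characters, the last chunk of a string being possibly shorter.
We replace the chunks by their lexicographic ranks with radix sort, and sort the resulting strings in time linear in their total length~\cite{ahu}.
\end{proof}

At most $n^{1/16}$ distinct nonempty strings are shorter than $b$, so $t=O(n/b)$.
Lemma~\ref{lemLyndon}(a) thus factorizes $T$ in $O(n/b)$ time.
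Giving all factors the same admissible exponent could make $X$ too long, so we choose the exponents individually.

\begin{lemma}\label{lemExponents}
In $O(n/b)$ time, we can compute admissible exponents with $n\le\sum_x e_x|T_x|=O(n)$.
\end{lemma}
\begin{proof}
We call a repetition $[s..f)$ of $T$ with period $p$ \emph{long} if $f-s\ge\max\{8p,4b\}$.
A long repetition is \emph{covered} if it is contained in $[s'+p'..f')$ for a long repetition $[s'..f')$ with period $p'$, and \emph{exposed} otherwise.
The string spelled by a covered repetition also occurs $p'$ positions earlier.
Let $\ell_x$ be the largest length of an exposed repetition with root $T_x$, or zero if there is none. We set
\[
e_x:=2+\left\lfloor\frac{\max\{\ell_x,\,8|T_x|,\,4b\}}{|T_x|}\right\rfloor .
\]

\block{Admissibility}
The string $T_x^{e_x-1}$ is longer than the maximum in this formula.
If it occurred in $T$, its leftmost occurrence would extend to an exposed repetition with root $T_x$ that is longer than $\ell_x$.
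So it does not occur in $T$.
Hence the exponents are admissible, and $e_x>\tau_x$ gives the lower bound on the sum.

\block{Length}
The \emph{core} $[s+3p..f-2p)$ of a long repetition contains at least $3/8$ of its positions.
Suppose that a position $q$ lies in the cores of distinct long repetitions $[s..f)$ and $[s'..f')$ with periods $p\le p'$.
They share fewer than $2p'$ positions.
If $s<s'+p'$, they would share $[q-2p'..q]$, and if $f>f'$, they would share $[q..q+2p']$.
So $[s..f)$ is covered.
The cores of the exposed repetitions are therefore disjoint, and these repetitions have total length at most $8n/3$.
It follows that
\[
\sum_x e_x|T_x|\le\sum_x(10|T_x|+4b+\ell_x)\le10n+4bt+8n/3=O(n).
\]

\block{Computation}
For each power of two $h\in[b..n]$, we apply Lemma~\ref{lemExtension} to all substrings $T[i..i+h)$ with $i\equiv1\pmod h$.
These are $O(n/b)$ queries.
They find every long repetition, since one of length $\ell$ contains such a substring with $\ell/4<h\le\ell/2$, and then $h>\max\{2p,b\}$.
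We keep the long repetitions and remove duplicates by radix sort.
To identify the covered ones, we sweep by increasing $s$ and maintain the largest $f'$ among the long repetitions with $s'+p'\le s$.
The periods of the exposed ones sum to $O(n)$, so Lemma~\ref{lemLyndon}(b) finds all their roots in $O(n/b)$ time.
Sorting these roots together with $T_1,\dots,T_t$ by Lemma~\ref{lemLyndon}(c) yields all $\ell_x$.
\end{proof}

\subsection{Correctness and Time Complexity}

\block{Bijective BWT}
We factorize $T$, compute the exponents of Lemma~\ref{lemExponents}, and write $X$ and $X'$.
To write a power of a factor shorter than $b$, we first extend the factor to a power with length in $[b..2b)$ by a lookup.
All this takes $O(n/b)$ time.

Given $\BWT(X)$ and $\BWT(X')$, we scan both from left to right.
If the current characters are equal, we advance in both strings.
Otherwise, or if $\BWT(X)$ is exhausted, we output the current character of $\BWT(X')$ and advance only there.
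By induction, the two scans reach the start of each run at the same time, and the scan outputs the surplus of each run of $\BWT(X')$.
By Lemma~\ref{lemDifference}, the output is $\BBWT(T)$.
Any $b$ consecutive steps depend only on the next $b$ characters of the two strings, so one lookup performs them.
The scan takes $O(n/b)$ time.

\block{Extended BWT}
We use the reduction of Bonomo et al.~\cite{bonomo}, but must avoid spending time on each short input string.
If $b>1$, we cut the input greedily into groups by lookups on the bit vector.
A group is either one string longer than $b$, or as many consecutive strings as fit into $b$ characters.
Two consecutive groups have more than $b$ characters, so there are $O(n/b)$ groups.
We count equal groups of the second kind, including their end marks, in a table, and unpack each distinct group once.

For every $b$, we now have $O(n/b)$ strings with multiplicities, of total length at most $n$.
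With Lemma~\ref{lemLyndon}, we replace them by their Lyndon conjugates and sort these decreasingly.
We concatenate them, each repeated according to its multiplicity, to a string $T$ of length $n$.
The Lyndon factors of $T$ are exactly these conjugates, so $\BBWT(T)$ is the desired eBWT.
Building $T$ takes $O(n/b)$ time.

\subsection{Space Complexity}

The reduction stores packed strings of total length $O(n)$, the data structure of Lemma~\ref{lemExtension}, $O(n/b)$ records of constant size, and tables of negligible size.
These take $O(n/b)$ words, which is $O(n\lg\sigma)$ bits.
This completes the proof of Theorem~\ref{thmReduction}.
Computing $\BWT(X)$ and $\BWT(X')$ with Lemma~\ref{lemBWT} proves Theorem~\ref{thmMain}.

\section{Conclusion}

We have constructed the BBWT and the eBWT in space proportional to the packed input, and in sublinear time on small alphabets.
The BBWT turned out to be the difference of two traditional BWTs, so any further progress on the traditional BWT carries over to both variants.
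The converse holds with one more alphabet symbol, because $\dol T$ is a Lyndon word and hence $\BWT(T\dol)=\BBWT(\dol T)$.
In addition, a faster way of splitting packed lists took all three transforms below $n/\sqrt{\lg n}$ time on constant alphabets.

\subsection*{Open Problems}
Our time bound is still far from the $O(n/\log_\sigma n)$ time for reading the input.
Since a grid row has to fit into a word, even a transposition in $O(D)$ time would only raise $\eps$ to $1/2$.
Can one save a factor of $\lg^{\Omega(1)}n$ instead?
We also ask whether the BBWT of a packed string can be inverted in $o(n)$ time.

\end{document}
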